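\documentclass[letterpaper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dist}{\operatorname{dist}}

\title[Restrictions of Hecke--Maass forms]{Power savings for restrictions of Hecke--Maass forms to arbitrary smooth curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $L^2$ norm of a Laplace eigenfunction on a curve in a surface is $O(\lambda^{1/4})$, and is $O(\lambda^{1/6})$ if the curve has nonvanishing geodesic curvature. We show that Hecke--Maass forms on a compact arithmetic hyperbolic surface satisfy the bound $O(\lambda^{1/8+\epsilon})$ on every smooth curve. We also obtain a power saving in $L^p$ for every $2\leq p\leq\infty$. On geodesic segments we prove the $L^2$ bound $O(\lambda^{1/12+\epsilon})$, and we prove the expected bound $O(\lambda^\epsilon)$ under a standard lower bound for Hecke eigenvalues. The proofs combine Park's analysis of nearly tangent geodesics with the amplification method of Iwaniec and Sarnak.
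\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact Riemannian surface, and let $e_\lambda$ be an $L^2$ normalized Laplace eigenfunction of frequency $\lambda\geq1$. This paper is about how large $e_\lambda$ can be along a fixed smooth curve $\gamma$ when $M$ is arithmetic.

We begin with what is known on general surfaces. Burq, G\'erard, and Tzvetkov \cite{BGT} and Hu \cite{Hu} proved that
\begin{align}\label{local}
\|e_\lambda\|_{L^p(\gamma)}\lesssim
\begin{cases}
\lambda^{\frac14}, & 2\leq p\leq4,\\
\lambda^{\frac12-\frac1p}, & 4\leq p\leq\infty.
\end{cases}
\end{align}
When the geodesic curvature of $\gamma$ does not vanish, they proved the stronger bound
\begin{align}\label{localcurved}
\|e_\lambda\|_{L^p(\gamma)}\lesssim\lambda^{\frac13-\frac1{3p}},\quad 2\leq p\leq4.
\end{align}
Both are attained on the round sphere. On hyperbolic surfaces, the $L^2$ bounds for closed geodesics and for geodesic circles go back to Reznikov \cite{Rez}, and the true size of the $L^2$ norm is expected to be $O(\lambda^\epsilon)$. Nonpositive curvature of $M$ is known to give logarithmic gains. For \eqref{localcurved} with $p<4$, Park \cite{Park} gained a factor $(\log\lambda)^{-1/2}$.

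One can hope to save a power of $\lambda$ when there are Hecke operators. Let $B$ be an indefinite quaternion division algebra over $\mathbb{Q}$, and let $R\subset B$ be an Eichler order. We identify $B\otimes\RR$ with $M_2(\RR)$, so that the reduced norm is the determinant, and we put
\begin{align*}
R(n)=\{\alpha\in R:\det\alpha=n\},\qquad X=R(1)\backslash\HH.
\end{align*}
The surface $X$ is compact. For $n$ prime to the discriminant of $R$, the operators
\begin{align*}
T_nf(z)=n^{-\frac12}\sum_{\alpha\in R(1)\backslash R(n)}f(\alpha z)
\end{align*}
are self-adjoint, commute with $\Delta$, and satisfy $T_mT_n=\sum_{d|(m,n)}T_{mn/d^2}$ (see \cite{IS}, \cite[Chapter 5]{Miy}). A \emph{Hecke--Maass form} is a function $\psi$ on $X$ with
\begin{align*}
-\Delta\psi=(\tfrac14+\lambda^2)\psi,\qquad T_n\psi=\lambda_\psi(n)\psi,\qquad\|\psi\|_{L^2(X)}=1.
\end{align*}
We always take $\lambda\geq1$, and we regard $\psi$ as a function on $\HH$.

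Iwaniec and Sarnak \cite{IS} proved $\|\psi\|_{L^\infty}\lesssim\lambda^{5/12+\epsilon}$. For a geodesic segment $\gamma$, Marshall \cite{Mar} proved $\|\psi\|_{L^2(\gamma)}\lesssim\lambda^{3/14+\epsilon}$. He reached the exponent $1/8$ under the Ramanujan conjecture together with a lower bound for Hecke eigenvalues. Another approach to geodesics is Bourgain's inequality $\|\psi\|_{L^2(\gamma)}\lesssim\lambda^{1/8}\|\psi\|_{L^4(X)}$ from \cite{Bou}. Where the $L^4$ bound of Humphries and Khan \cite{HK} applies, this gives the exponent $11/76$, and it can never give less than $1/8$. Hou and Huang \cite{HH} used amplification and microlocal Kakeya--Nikodym estimates to bound $L^p(X)$ norms. For special curves on the modular surface, Fourier expansions give essentially sharp results; see Ghosh, Reznikov, and Sarnak \cite{GRS}.

These results leave open whether the exponent $1/6$ in \eqref{localcurved} can be lowered for Hecke--Maass forms. We know of no earlier power saving, even for a geodesic circle with arbitrary center. The concentration to be excluded is of a different kind from that at a point or along a geodesic. The spherical harmonics that attain $\lambda^{1/6}$ on a small circle have that circle as a caustic, and their mass is spread over all the geodesics tangent to it. Their sup norm is only $O(\lambda^{1/6})$ and their $L^4$ norm is $O(\lambda^\epsilon)$.

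Our main result answers this question. It requires no hypothesis on the curvature of $\gamma$.

\begin{theorem}\label{thm:curves}
Let $\gamma:[0,1]\to\HH$ be a smooth unit-speed curve. For every Hecke--Maass form $\psi$ on $X$ and every $\epsilon>0$,
\begin{align*}
\|\psi\|_{L^2(\gamma)}\leq C\lambda^{\frac18+\epsilon}.
\end{align*}
More generally,
\begin{align*}
\|\psi\|_{L^p(\gamma)}\leq C\lambda^{\sigma(p)+\epsilon},\qquad
\sigma(p)=\begin{cases}
\frac14-\frac1{4p}, & 2\leq p\leq\frac72,\\
\frac5{12}-\frac5{6p}, & \frac72\leq p\leq\infty.
\end{cases}
\end{align*}
The constant depends only on $X$, $\epsilon$, and bounds for the geodesic curvature of $\gamma$ and its derivatives.
\end{theorem}

For every $p$, the exponent $\sigma(p)$ is smaller than those in \eqref{local} and \eqref{localcurved}. At $p=\infty$ it is the exponent of Iwaniec and Sarnak. On geodesics we can do better.

\begin{theorem}\label{thm:geodesics}
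Let $\gamma$ be a geodesic segment of length one. For every Hecke--Maass form $\psi$ on $X$ and every $\epsilon>0$,
\begin{align*}
\|\psi\|_{L^p(\gamma)}\leq C\begin{cases}
\lambda^{\frac1{12}+\epsilon}, & 2\leq p\leq\frac52,\\
\lambda^{\frac5{12}-\frac5{6p}+\epsilon}, & \frac52\leq p\leq\infty.
\end{cases}
\end{align*}
Suppose in addition that, for some $\eta>0$,
\begin{align}\label{hyp}
\sum_{\substack{L\leq q\leq2L\\ q\text{ prime}}}|\lambda_\psi(q)|\geq\lambda^{-\eta}L\quad\text{whenever }\lambda^\eta\leq L\leq\lambda^{\frac12}.
\end{align}
Then $\|\psi\|_{L^2(\gamma)}\leq C\lambda^{\eta+\epsilon}$. The constants depend only on $X$ and $\epsilon$.
\end{theorem}

The hypothesis \eqref{hyp} is of the type used in \cite{Mar}, and it is expected to hold for every $\eta>0$ once $\lambda$ is large. We do not prove it, so the bound $O(\lambda^\epsilon)$ on geodesics remains conditional. All our other estimates are unconditional. We do not expect their exponents to be sharp.

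Since the constants are uniform, we also obtain bounds on the $\delta$-neighborhood $N_\delta(\gamma)$ of $\gamma$.

\begin{corollary}\label{cor}
Let $\gamma$ be as in Theorem \ref{thm:curves}, and let $\delta>0$ be small. Then
\begin{align*}
\int_{N_\delta(\gamma)}|\psi|^2\leq C\delta\lambda^{\frac14+\epsilon}.
\end{align*}
If $\gamma$ is a geodesic, then $\frac14$ may be replaced by $\frac16$. In particular, the mass of $\psi$ in a geodesic tube of radius $\lambda^{-1/2}$ is $O(\lambda^{-1/3+\epsilon})$.
\end{corollary}

For curves of nonvanishing curvature, the sharp bound on general surfaces is $\lambda^\epsilon\min(\delta\lambda^{1/3},\delta^{1/2})$ when $\delta\leq\lambda^{-1/2}$, by \cite{BGT} and Gao, Miao, and Xi \cite{GMX}. Corollary \ref{cor} improves this by a power whenever $\delta\leq\lambda^{-1/2-c}$ with $c>0$.

\subsection*{Outline of the work}
Our starting point is the argument of Park \cite{Park}. He decomposes an eigenfunction dyadically according to the angle $\theta$ that it makes with $\gamma$, building on \cite{SS, BS}, and bounds each part by $\theta^{-1/2}$ in $L^2(\gamma)$. His key observation concerns geodesics that are nearly tangent both to $\gamma$ and to a translate of $\gamma$ by a deck transformation. Curvature confines their endpoints to arcs of length $\theta$, and so the translate contributes only $\lambda^{1/2}\theta$ to the $TT^*$ operator, rather than $\theta^{-1}$. For small $\theta$ this is a power saving, and it is what amplification needs. We apply it to the elements of $R(n)$.

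In \S\ref{S:reduction}, we carry out the angular decomposition and reduce both theorems to Propositions \ref{prop:high}--\ref{prop:geo}. Marshall \cite{Mar} also uses a frequency decomposition along the curve.

In \S\ref{S:local}, we estimate the interaction of two short arcs. Unlike a deck transformation, an element of $R(n)$ may move one arc very close to another, and we keep track of this.

In \S\ref{S:amplification}, we count such elements and apply the amplifier of \cite{IS}. The set in which we must count depends on an arbitrary smooth curve, so it has no algebraic structure. Lemma \ref{lem:count} deals with this by bounding the count in terms of covering numbers alone. It rests on the repulsion between rational points on a quadric, a principle familiar from Diophantine approximation \cite{KM}. That square determinants can be counted more efficiently than general ones is also known from the sup norm problem \cite{BM, HT}.

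Corollary \ref{cor} is proved in \S\ref{S:cor}.

\subsection*{Notation}
\begin{enumerate}
\item We fix $0<\epsilon<1/100$ and take $\lambda$ large. Implied constants in $\lesssim$, $\approx$, and $O(\cdot)$ may depend on $X$, $\epsilon$, and the curvature bounds for $\gamma$.
\item $U\lessapprox V$ means $U\lesssim\lambda^{C\epsilon}V$ with $C$ absolute. A quantity is \emph{negligible} if it is $O_N(\lambda^{-N})$ for every $N$.
\item The geodesic curvature of $\gamma$ is $\kappa_\gamma$. The letters $q,q'$ denote primes not dividing the discriminant of $R$.
\item We identify $G=PSL_2(\RR)$ with the unit tangent bundle of $\HH$, and $u(s)\in G$ corresponds to $\gamma'(s)$. The geodesic determined by $u\in G$ runs from $u\cdot0$ to $u\cdot\infty$.
\item We write $a(\tau)z=e^\tau z$ and $n(x)z=z+x$, and $r(\vartheta)$ is the rotation about $i$ by the angle $\vartheta$. We put $A=\{a(\tau):\tau\in\RR\}$.
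\item For $\det\alpha>0$, we write $[\alpha]$ for the image of $\alpha/\sqrt{\det\alpha}$ in $G$.
\item After a translation by $R(1)$, all curves and group elements below lie in fixed compact sets. There we measure distance in $G$ with a matrix norm, and $\cN(\Omega,\delta)$ is the least number of balls of radius $\delta$ that cover $\Omega$.
\end{enumerate}

\section{Some Tools and Reductions for Theorems \ref{thm:curves} and \ref{thm:geodesics}}\label{S:reduction}

We extend $\gamma$ smoothly past its endpoints. An interval $I$ of length $\Lambda\in[\lambda^{-5/6},\lambda^{-\epsilon}]$ is called \emph{admissible} if there is a number $\kappa$ with $\lambda^{-1}\leq\kappa\lesssim1$ such that, on the triple interval $3I$,
\begin{align}\label{adm}
|\partial_s^j\kappa_\gamma|\leq C_j\kappa\Lambda^{-j}\ \text{ for all }j\geq0,\qquad\text{and either }\ \kappa=\lambda^{-1}\ \text{ or }\ |\kappa_\gamma|\gtrsim\kappa.
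\end{align}
On a geodesic, every interval of length $\lambda^{-\epsilon}$ is admissible with $\kappa=\lambda^{-1}$.

\begin{lemma}\label{lem:whitney}
Apart from a set of measure $O(\lambda^{-5/6+\epsilon})$, the interval $[0,1]$ is covered by $O(\lambda^\epsilon\log\lambda)$ admissible intervals.
\end{lemma}

\begin{proof}
It suffices to treat one interval of length $\lambda^{-\epsilon}$. Let $Q$ be the Taylor polynomial of $\kappa_\gamma$ of degree $\lceil1/\epsilon\rceil$ at its center. On any fixed dilate of the interval,
\begin{align*}
|\partial_s^j(\kappa_\gamma-Q)|\leq C_j\lambda^{-1+j\epsilon},\quad j\geq0.
\end{align*}
Discard the points within $C\lambda^{-5/6}$ of the real part of a complex zero of $Q$. If $Q\equiv0$, discard nothing. A Whitney decomposition covers the rest by $O(\log\lambda)$ intervals $I$, with $\lambda^{-5/6}\leq|I|\leq\lambda^{-\epsilon}$, such that $3I$ is at distance at least $|I|$ from these real parts. Let $s_I$ be the center of $I$. Factoring $Q$ shows that $|Q|\approx|Q(s_I)|$ and $|\partial_s^jQ|\lesssim|Q(s_I)||I|^{-j}$ on $3I$. If $|Q(s_I)|\geq C\lambda^{-1}$ with $C$ large, then \eqref{adm} holds with $\kappa=|Q(s_I)|$. Otherwise it holds with $\kappa=\lambda^{-1}$.
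\end{proof}

From now on we fix an admissible interval $I$. Let $\chi_I$ be a bump function adapted to $2I$ and equal to $1$ on $I$, and put
\begin{align*}
v(s)=\chi_I(s)\psi(\gamma(s)),\qquad\ell(\theta)=\min(\Lambda,\theta/\kappa).
\end{align*}
The tangent to $\gamma$ turns by $O(\theta)$ along an arc of length $\ell(\theta)$. Let $\theta_0$ be the least power of $2$ for which $\lambda\theta_0^2\ell(\theta_0)\geq\lambda^\epsilon$. Then
\begin{align}\label{theta0}
\lambda\theta_0^2\ell(\theta_0)\approx\lambda^\epsilon,\qquad\lambda^{-\frac12+\frac\epsilon2}\leq\theta_0\ll1.
\end{align}

A wave of frequency $\lambda$ that meets $\gamma$ at the angle $\omega$ oscillates along $\gamma$ with frequency $\nu=\lambda\cos\omega$. Accordingly, for dyadic $\theta\in[\theta_0,1]$, we define
\begin{align*}
E_\theta=\{\nu:\tfrac18\theta^2\leq1-\nu/\lambda\leq\tfrac32\theta^2\}\quad\text{if }\theta>\theta_0,\qquad E_{\theta_0}=\{\nu:|1-\nu/\lambda|\leq\tfrac32\theta_0^2\}.
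\end{align*}
Choose a smooth partition of unity
\begin{align*}
1=\beta_\infty(\nu)+\sum_{\theta_0\leq\theta\leq1}\big(\beta_\theta(\nu)+\beta_\theta(-\nu)\big),
\end{align*}
where $\beta_\theta$ is a real bump function adapted to $E_\theta$, and $\beta_\infty$ is supported where $|\nu|\geq\lambda(1+\theta_0^2)$. Put $v_\theta=\beta_\theta(D)v$ and $v_\infty=\beta_\infty(D)v$. Reversing the orientation of $\gamma$ interchanges $\nu$ and $-\nu$, so the terms $\beta_\theta(-D)v$ need no separate treatment.

\begin{proposition}\label{prop:high}
The norm $\|v_\infty\|_{L^\infty}$ is negligible.
\end{proposition}

\begin{proposition}\label{prop:L2}
We have $\|v_\theta\|_{L^2}^2\lessapprox\min(\theta^{-1},\ \theta^{-1/2}+\lambda^{1/2}\theta)$.
\end{proposition}

\begin{proposition}\label{prop:sup}
We have $\|v_\theta\|_{L^\infty}^2\lessapprox\lambda^{5/6}\theta^{4/3}$.
\end{proposition}

\begin{proposition}\label{prop:geo}
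If $\gamma$ is a geodesic, then $\|v_\theta\|_{L^2}^2\lessapprox\theta^{-1/3}$. If moreover \eqref{hyp} holds, then $\|v_\theta\|_{L^2}^2\lessapprox\lambda^{2\eta}$.
\end{proposition}

We now deduce the theorems from these propositions. There are $O(\log\lambda)$ values of $\theta$, and $\epsilon$ is arbitrary, so it is enough to bound each $v_\theta$ up to $\lessapprox$.

If $\gamma$ is a geodesic, then Propositions \ref{prop:sup} and \ref{prop:geo} and H\"older's inequality give
\begin{align*}
\|v_\theta\|_{L^p}\lessapprox\lambda^{\frac5{12}-\frac5{6p}}\,\theta^{\frac23-\frac5{3p}}.
\end{align*}
On the range $\lambda^{-1/2}\leq\theta\leq1$, the right side is largest at an endpoint, where it equals $\lambda^{1/12}$ or $\lambda^{5/12-5/(6p)}$. This gives the first part of Theorem \ref{thm:geodesics}, and in particular $\|\psi\|_{L^\infty}\lessapprox\lambda^{5/12}$. The second part follows directly from Proposition \ref{prop:geo}.

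Now let $\gamma$ be any smooth curve. By the sup norm bound, the exceptional set in Lemma \ref{lem:whitney} contributes $\lessapprox\lambda^{5/12-5/(6p)}$ to the $L^p$ norm. If $\theta\leq\lambda^{-1/4}$, then Propositions \ref{prop:L2} and \ref{prop:sup} give $\|v_\theta\|_{L^2}\lessapprox\lambda^{1/8}$ and $\|v_\theta\|_{L^\infty}\lessapprox\lambda^{1/4}$. Hence $\|v_\theta\|_{L^p}\lessapprox\lambda^{1/4-1/(4p)}$. If $\lambda^{-1/4}\leq\theta\leq1$, they give
\begin{align*}
\|v_\theta\|_{L^p}\lessapprox\lambda^{\frac5{12}-\frac5{6p}}\,\theta^{\frac23-\frac7{3p}}\leq\max\big(\lambda^{\frac14-\frac1{4p}},\lambda^{\frac5{12}-\frac5{6p}}\big)=\lambda^{\sigma(p)}.
\end{align*}
This gives Theorem \ref{thm:curves}. It remains to prove the four propositions.

\subsection{The pre-trace inequality}
Choose an even Schwartz function $\rho\geq0$ with $\rho(0)=1$ and $\operatorname{supp}\widehat\rho\subset[-\frac12,\frac12]$. Put
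\begin{align*}
h(t)=\big(\rho(t-\lambda)+\rho(t+\lambda)\big)^2.
\end{align*}
Then $h\geq0$ on $\RR\cup i\RR$ and $h(\lambda)\geq1$. Let $K(x,y)$ be the point-pair invariant with Selberg transform $h$. It vanishes for $\dist(x,y)>1$, and
\begin{align}\label{inversion}
K(x,y)=\frac1{2\pi}\int_0^\infty h(t)\varphi_t(x,y)\,t\tanh(\pi t)\,dt,\qquad
\varphi_t(x,y)=\int_{\partial\HH}P(x,b)^{\frac12-it}P(y,b)^{\frac12+it}\,db.
\end{align}
Here $P$ is the Poisson kernel normalized at $i$, and $db$ is the visual probability measure at $i$. The spherical function satisfies $\varphi_t=\varphi_{-t}$. For these facts see \cite[Chapter 1]{Iwa} and \cite[Introduction, \S4]{Hel}. The standard bound $|\varphi_t(x,y)|\lesssim(1+|t|\dist(x,y))^{-1/2}$ at bounded distances gives
\begin{align}\label{Kbound}
|K(x,y)|\lesssim\lambda^{\frac12}\dist(x,y)^{-\frac12}.
\end{align}

For compactly supported complex measures $\mu,\mu'$ on $\HH$ and $g\in G$, write
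\begin{align*}
\mathcal I(\mu,\mu';g)=\iint K(x,gy)\,d\mu(x)\,\overline{d\mu'(y)}.
\end{align*}
Complete $\psi$ to an orthonormal basis $\{\psi_j\}$ of joint eigenfunctions of $\Delta$ and the $T_n$, with spectral parameters $t_j$. Applying $T_n$ to the pre-trace formula gives
\begin{align*}
\sum_jh(t_j)\lambda_{\psi_j}(n)\overline{\psi_j(x)}\psi_j(y)=\frac1{2\sqrt n}\sum_{\alpha\in R(n)}K(x,\alpha y).
\end{align*}
Let $\mathcal A$ be a real linear combination of Hecke operators. Write $\mathcal A^2=\sum_ny_nT_n$ and $\mathcal A\psi=\mathcal A(\psi)\psi$. We multiply the last identity by $y_n$, sum over $n$, and integrate against $d\mu(x)\overline{d\mu(y)}$. Every term on the spectral side is then nonnegative, and so
\begin{align}\label{pretrace}
\mathcal A(\psi)^2\Big|\int\overline\psi\,d\mu\Big|^2\leq\sum_n\frac{|y_n|}{\sqrt n}\sum_{\alpha\in R(n)}|\mathcal I(\mu,\mu;[\alpha])|.
\end{align}

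\section{Local Estimates and Proof of Proposition \ref{prop:high}}\label{S:local}

No arithmetic is used in the estimates of this section. Fix a dyadic $\theta\in[\theta_0,1]$, a length $\ell$ with
\begin{align}\label{ell}
\frac{\lambda^\epsilon}{\lambda\theta^2}\leq\ell\leq\ell(\theta),
\end{align}
and a function $f$ with $\|f\|_{L^2}\leq1$ whose Fourier transform is supported in $E_\theta$. Let $c>0$ be a sufficiently small constant. Suppose that $J\subset3I$ is an interval of length $c\ell$, and that $\chi_J$ is supported in $J$ with $|\partial_s^j\chi_J|\leq C_j\ell^{-j}$. We call the measure
\begin{align*}
\mu_J=\gamma_*(\chi_Jf\,ds)
\end{align*}
a \emph{piece}. We write $s_J$ for the center of $J$, and we put
\begin{align*}
u_J=u(s_J),\qquad m_J=\|\chi_Jf\|_{L^2}+\lambda^{-1}.
\end{align*}

For $b\in\partial\HH$, let $\omega(s)=\omega(s,b)$ be the oriented angle from $\gamma'(s)$ to the unit vector that points toward $b$. Let $\omega_J=\omega(s_J,b)\in[-\pi,\pi]$, and let $\phi_b(s)=\log P(\gamma(s),b)$. The gradient of $\log P(\cdot,b)$ is the unit vector field pointing toward $b$, and its level curves are horocycles, which have curvature $1$. Therefore
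\begin{align}\label{ode}
\phi_b'=\cos\omega,\qquad\omega'=\sin\omega-\kappa_\gamma.
\end{align}
Also $|\partial_b\omega|\approx1$, and all $b$-derivatives of $\omega$ are bounded. We define
\begin{align*}
\widetilde\mu_J(t,b)=\int e^{(\frac12-it)\phi_b(s)}\chi_J(s)f(s)\,ds.
\end{align*}

\begin{lemma}\label{lem:transform}
Suppose that $|t-\lambda|\leq\lambda^{\epsilon/2}$.
\begin{enumerate}
\item $\widetilde\mu_J(t,b)$ is negligible unless $\dist(b,u_J\cdot\infty)\lesssim\theta$.
\item $\widetilde\mu_J(-t,b)$ is negligible unless $\dist(b,u_J\cdot0)\lesssim\theta$.
\item $\int|\widetilde\mu_J(t,b)|^2\,db\lessapprox(\lambda\theta)^{-1}m_J^2$.
\end{enumerate}
The same statements hold for the translate of $\mu_J$ by a bounded $g\in G$, with $gu_J$ in place of $u_J$.
\end{lemma}

\begin{proof}
The translate $g\gamma$ has the same geodesic curvature as $\gamma$, so we need only consider $\mu_J$.

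Put $\Theta=\theta+|\omega_J|$. By \eqref{adm} and \eqref{ell}, we have $|\partial_s^j\kappa_\gamma|\lesssim\theta\ell^{-1-j}$. Gronwall's inequality and induction in \eqref{ode} then show that, on $J$,
\begin{align}\label{omega}
|\omega-\omega_J|\lesssim c\,\Theta,\qquad|\partial_s^j\omega|\lesssim\Theta\ell^{-j},\qquad|\partial_s^j\cos\omega|\lesssim\Theta^2\ell^{-j}\quad(j\geq1).
\end{align}
The first implied constant does not depend on $c$. Define
\begin{align*}
\mathcal B=\{b:\tfrac1{16}\theta^2\leq1-\cos\omega_J\leq\tfrac74\theta^2\},
\end{align*}
omitting the lower bound when $\theta=\theta_0$.

Suppose that $b\notin\mathcal B$ and $\nu\in E_\theta$. Then $|\nu/\lambda-\cos\omega_J|\gtrsim\Theta^2$. Since $c$ is small and $\lambda\theta^2\geq\lambda^\epsilon$, it follows that
\begin{align}\label{nonstat}
|\nu-t\cos\omega(s)|\gtrsim\lambda\Theta^2,\quad s\in J.
\end{align}
The left side is the size of the derivative of the phase in
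\begin{align}\label{osc}
\int e^{i(\nu s-t\phi_b(s))}e^{\frac12\phi_b(s)}\chi_J(s)\,ds.
\end{align}
By \eqref{omega} and \eqref{ell}, each integration by parts gains a factor $(\lambda\Theta^2\ell)^{-1}\leq\lambda^{-\epsilon}$. Thus \eqref{osc} is negligible. Since $\|\widehat f\|_{L^1}\lesssim\lambda^{1/2}$, the quantity $\widetilde\mu_J(t,b)$ is negligible for $b\notin\mathcal B$. This proves (1).

When $t$ is replaced by $-t$, the derivative of the phase becomes $\nu-t\cos\omega^*$, where $\omega^*$ is the angle measured from $-\gamma'(s)$. This angle satisfies $(\omega^*)'=-\sin\omega^*-\kappa_\gamma$, and the same argument proves (2).

In (3) we may restrict the integral to $\mathcal B$. If $\theta=\theta_0$, then the Cauchy--Schwarz inequality bounds it by $C\theta_0\ell m_J^2$, which suffices by \eqref{theta0}. If $\theta>\theta_0$, choose a cutoff $\zeta(b)\geq0$ that equals $1$ on $\mathcal B$, is smooth at the scale $\theta$, and is supported on two arcs of length $O(\theta)$ on which $|\sin\omega_J|\approx\theta$. By \eqref{omega}, $\sin\omega$ does not change sign on $J$ when $b\in\operatorname{supp}\zeta$. Hence, for $s,s'\in J$,
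\begin{align*}
|\partial_b(\phi_b(s)-\phi_b(s'))|=\Big|\int_{s'}^s\sin\omega\;\partial_b\omega\Big|\approx\theta|s-s'|.
\end{align*}
The higher $b$-derivatives of $\phi_b(s)-\phi_b(s')$ are $O(|s-s'|)$. Integrating by parts in $b$, we find
\begin{align*}
\Big|\int e^{(\frac12-it)\phi_b(s)+(\frac12+it)\phi_b(s')}\zeta(b)\,db\Big|\lesssim\theta\,(1+\lambda\theta^2|s-s'|)^{-2}.
\end{align*}
The integral of the right side in $s$ is $O((\lambda\theta)^{-1})$, and (3) follows from Young's inequality.
\end{proof}

We next describe the elements $g$ that make two pieces interact. Let $C_0$ be a large constant, and define
\begin{align*}
\Omega(d)=\{a(\tau)n(x)r(\vartheta):|\tau|\leq C_0d,\ |x|\leq C_0\min(d,\theta),\ |\vartheta|\leq C_0\theta\}.
\end{align*}
In sums over $d$, the variable runs over the numbers $\ell,2\ell,4\ell,\dots$ that are at most $4$. We attach to them the weights
\begin{align}\label{weight}
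w(\ell)=1,\qquad w(d)=\min\big(1,\lambda^{\frac12}\theta\ell d^{-\frac12}\big)\quad\text{for }d>\ell.
\end{align}

\begin{lemma}\label{lem:interaction}
For any two pieces, any $g\in G$, and any $N$,
\begin{align*}
|\mathcal I(\mu_J,\mu_{J'};g)|\lessapprox\theta^{-1}m_Jm_{J'}\Big(\sum_dw(d)\,\mathbf 1_{\Omega(d)}(u_J^{-1}gu_{J'})+O_N(\lambda^{-N})\Big).
\end{align*}
\end{lemma}

\begin{proof}
By the support property of $K$, we may assume that $\dist(\gamma(s_J),g\gamma(s_{J'}))\leq2$. Let $d$ be the least of the numbers $2^j\ell$, $j\geq0$, that is at least this distance. Let $\mu'$ be the translate of $\mu_{J'}$ by $g$. By \eqref{inversion} and the identity $\varphi_t=\varphi_{-t}$,
\begin{align}\label{plancherel}
\mathcal I(\mu_J,\mu_{J'};g)=\frac1{2\pi}\int_0^\infty h(t)\,t\tanh(\pi t)\int\widetilde\mu_J(\pm t,b)\,\overline{\widetilde{\mu'}(\pm t,b)}\,db\,dt,
\end{align}
and this holds with either choice of sign. The range $|t-\lambda|>\lambda^{\epsilon/2}$ is negligible.

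We apply Lemma \ref{lem:transform}(1) with the plus sign and Lemma \ref{lem:transform}(2) with the minus sign. They show that \eqref{plancherel} is negligible unless $u_J^{-1}gu_{J'}$ moves both $0$ and $\infty$ by $O(\theta)$ along the boundary circle. In that case its off-diagonal entries are $O(\theta)$, so its Iwasawa coordinates satisfy $|x|+|\vartheta|\lesssim\theta$. It also moves $i$ by at most $d$, so $|\tau|+|x|\lesssim d$. Therefore it lies in $\Omega(d)$.

Lemma \ref{lem:transform}(3) and the Cauchy--Schwarz inequality show that \eqref{plancherel} is $\lessapprox\theta^{-1}m_Jm_{J'}$. If $d>\ell$, then the supports of $\mu_J$ and $\mu'$ are at distance $\gtrsim d$. Their total variations are at most $\ell^{1/2}m_J$ and $\ell^{1/2}m_{J'}$. So \eqref{Kbound} gives the second bound $C\lambda^{1/2}d^{-1/2}\ell\,m_Jm_{J'}$. These two bounds give the weight \eqref{weight}.
\end{proof}

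The next lemma is where the curvature of $\gamma$ enters. It plays the role of the support lemma in \cite[\S4]{Park}.

\begin{lemma}\label{lem:tangent}
Let $\ell=\ell(\theta)$, and consider a family of pieces whose intervals have bounded overlap. For each $J$ and each $g\in G$, there are $O(1)$ intervals $J'$ with $u_J^{-1}gu_{J'}\in\Omega(4)$.
\end{lemma}

\begin{proof}
If $\ell=\Lambda$, then the whole family has $O(1)$ members. Otherwise $\ell=\theta/\kappa$ and $\kappa>\lambda^{-1}$. By \eqref{adm}, $\kappa_\gamma$ then has constant sign and size $\approx\kappa$ on $3I$.

Suppose that $J'$ and $J''$ both have the stated property. Then $u_{J'}^{-1}u_{J''}$ is within $O(\theta)$ of $A$. For $b=u_{J'}\cdot\infty$, we thus have $\omega(s_{J'})=0$ and $|\omega(s_{J''})|\lesssim\theta$. On the other hand, \eqref{ode} gives
\begin{align*}
\omega(s)=-\int_{s_{J'}}^s\exp\Big(\int_{s'}^s\frac{\sin\omega}{\omega}\Big)\kappa_\gamma(s')\,ds',
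\end{align*}
so that $|\omega(s)|\approx\kappa|s-s_{J'}|$ on $3I$. Hence $|s_{J''}-s_{J'}|\lesssim\theta/\kappa=\ell$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:high}}
Elliptic regularity gives $\|\partial_s^jv\|_{L^\infty}\lesssim\lambda^{j+C}$. Hence the frequencies $|\nu|\geq\lambda^2$ contribute a negligible amount to $v_\infty$.

By symmetry, it remains to consider $\lambda(1+\theta_0^2)\leq\nu\leq\lambda^2$. Split $\chi_I$ into bump functions $\chi_J$ with $\ell=\ell(\theta_0)$. For these $\nu$, the inequality \eqref{nonstat} holds for every $b$, with $\theta=\theta_0$. So \eqref{osc} is negligible for every $b$. Let $\mu=\gamma_*(\chi_Ie^{i\nu s}ds)$. By \eqref{plancherel} with the plus sign, $\mathcal I(\mu,\mu;g)$ is negligible, and it vanishes for all but $O(1)$ elements of $R(1)$. Then \eqref{pretrace} with $\mathcal A=T_1$ shows that $\widehat v(\nu)$ is negligible. Integrating in $\nu$ proves the proposition. \qed

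\section{Proof of Theorems \ref{thm:curves} and \ref{thm:geodesics}}\label{S:amplification}

In this section we prove Propositions \ref{prop:L2}, \ref{prop:sup}, and \ref{prop:geo}. The amplifier will produce determinants of two kinds, namely products of two primes and squares. We count them as follows.

\begin{lemma}\label{lem:count}
Let $\Omega$ be a subset of a fixed compact set in $G$, and let $Y\geq1$. Then
\begin{align}
\#\{\alpha\in R:0<\det\alpha\leq Y^2,\ [\alpha]\in\Omega\}&\lesssim Y\,\cN(\Omega,Y^{-1}),\label{count1}\\
\sum_{1\leq m\leq Y}\#\{\alpha\in R(m^2):[\alpha]\in\Omega\}&\lesssim\sum_{\substack{1\leq Z\leq Y\\ Z\text{ dyadic}}}\frac YZ\,\cN(\Omega,Z^{-1}).\label{count2}
\end{align}
\end{lemma}

\begin{proof}
Suppose that $[\alpha]$ lies in a given ball of radius $Y^{-1}$ and that $\det\alpha\leq Y^2$. Then $\alpha$ is within $O(1)$ of a fixed line segment of length $O(Y)$ in $M_2(\RR)$. The lattice $R$ has $O(Y)$ such points. This proves \eqref{count1}.

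For $\xi\in B$ with $\det\xi=1$, let the \emph{denominator} $m(\xi)$ be the least positive integer $m$ with $m\xi\in R$. If $\xi\neq\xi'$ are two such elements, then
\begin{align*}
\det(\xi-\xi')=2-\operatorname{tr}(\xi\,\overline{\xi'})\in\frac1{m(\xi)m(\xi')}\mathbb Z,
\end{align*}
where the bar denotes quaternion conjugation. This number is not zero, because $B$ is a division algebra. The determinant is a quadratic form on $M_2(\RR)$, and so
\begin{align*}
\|\xi-\xi'\|\gtrsim\big(m(\xi)m(\xi')\big)^{-\frac12}.
\end{align*}
Consequently there are $O(\cN(\Omega,Z^{-1}))$ elements $\xi$ with $[\xi]\in\Omega$ and $Z\leq m(\xi)<2Z$. Each pair $(m,\alpha)$ counted in \eqref{count2} gives such an element $\xi=\alpha/m$, for some dyadic $Z\leq Y$, and $m(\xi)$ divides $m$. Hence each $\xi$ comes from at most $Y/Z$ pairs.
\end{proof}

We now combine this with \S\ref{S:local}. Let $\mathcal J$ be either a single piece, with any $\ell$ allowed by \eqref{ell}, or a family of pieces as in Lemma \ref{lem:tangent}. In both cases $\#\mathcal J\leq\lambda$, and so $\sum_Jm_J^2\lesssim1$. Put
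\begin{align*}
\mu=\sum_{J\in\mathcal J}\mu_J,\qquad\Omega_J(d)=\bigcup_{J'\in\mathcal J}u_J\,\Omega(d)\,u_{J'}^{-1}.
\end{align*}

\begin{lemma}\label{lem:amp}
We have
\begin{align}\label{amp0}
\Big|\int\overline\psi\,d\mu\Big|^2\lessapprox\theta^{-1}.
\end{align}
Let $1\leq L\leq\lambda$, and let $F\geq1$ be a nondecreasing function such that
\begin{align}\label{cover}
\sum_dw(d)\,\cN(\Omega_J(d),Y^{-1})\lessapprox YF(Y)\quad\text{for all }J\in\mathcal J\text{ and }1\leq Y\leq4L^2.
\end{align}
Then
\begin{align}
\Big(\sum_{L\leq q\leq2L}|\lambda_\psi(q)|\Big)^2\Big|\int\overline\psi\,d\mu\Big|^2&\lessapprox\theta^{-1}LF(2L),\label{amp1}\\
\Big|\int\overline\psi\,d\mu\Big|^2&\lessapprox\theta^{-1}\Big(\frac{F(2L)}L+\frac{F(4L^2)}{L^2}\Big).\label{amp2}
\end{align}
\end{lemma}

\begin{proof}
Let $\mathcal S$ be a set of positive integers of size $O(\lambda^4)$, and write
\begin{align*}
\Sigma(\mathcal S)=\sum_{n\in\mathcal S}\sum_{\alpha\in R(n)}|\mathcal I(\mu,\mu;[\alpha])|\leq\sum_{J,J'}m_Jm_{J'}M_{JJ'},\qquad
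M_{JJ'}=\sum_{n\in\mathcal S}\sum_{\alpha\in R(n)}\frac{|\mathcal I(\mu_J,\mu_{J'};[\alpha])|}{m_Jm_{J'}}.
\end{align*}
Conjugation preserves $R(n)$ and inverts $[\alpha]$, so the matrix $(M_{JJ'})$ is symmetric. By Schur's test, $\Sigma(\mathcal S)\lesssim\sup_J\sum_{J'}M_{JJ'}$. Only $\lambda^{O(1)}$ elements $\alpha$ contribute, by \eqref{count1}. Lemmas \ref{lem:interaction} and \ref{lem:tangent} therefore give
\begin{align}\label{schur}
\Sigma(\mathcal S)\lessapprox\theta^{-1}\Big(1+\sup_J\sum_dw(d)\,\#\{\alpha\in R:\det\alpha\in\mathcal S,\ [\alpha]\in\Omega_J(d)\}\Big).
\end{align}
In particular $\Sigma(\{1\})\lessapprox\theta^{-1}$, and \eqref{pretrace} with $\mathcal A=T_1$ gives \eqref{amp0}.

Inserting Lemma \ref{lem:count} and \eqref{cover} into \eqref{schur}, we obtain, for $1\leq Y\leq4L^2$,
\begin{align}\label{sigma}
\Sigma(\{n:n\leq Y^2\})\lessapprox\theta^{-1}Y^2F(Y),\qquad\Sigma(\{m^2:m\leq Y\})\lessapprox\theta^{-1}YF(Y).
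\end{align}

Let $\mathcal P$ be the set of primes $q\in[L,2L]$. First take $\mathcal A=\sum_{q\in\mathcal P}x_qT_q$, where $x_q=\pm1$ is chosen so that $x_q\lambda_\psi(q)\geq0$. Then
\begin{align*}
\mathcal A^2=\#\mathcal P+\sum_{q,q'}x_qx_{q'}T_{qq'}.
\end{align*}
By the first bound in \eqref{sigma} with $Y=2L$, the right side of \eqref{pretrace} is
\begin{align*}
\lessapprox\theta^{-1}\big(L+L^{-1}\cdot L^2F(2L)\big).
\end{align*}
This proves \eqref{amp1}.

Next take $\mathcal A=\sum_{q\in\mathcal P}x_qT_{q^2}$, where now $x_q\lambda_\psi(q^2)\geq0$. Then
\begin{align*}
\mathcal A^2=\#\mathcal P+\sum_qT_{q^2}+\sum_{q,q'}x_qx_{q'}T_{(qq')^2}.
\end{align*}
The second bound in \eqref{sigma}, with $Y=2L$ and $Y=4L^2$, gives
\begin{align}\label{amp3}
\Big(\sum_{q\in\mathcal P}|\lambda_\psi(q^2)|\Big)^2\Big|\int\overline\psi\,d\mu\Big|^2\lessapprox\theta^{-1}\big(L+F(2L)+F(4L^2)\big).
\end{align}

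Since $\lambda_\psi(q)^2-\lambda_\psi(q^2)=1$, at least one of $|\lambda_\psi(q)|$ and $|\lambda_\psi(q^2)|$ is at least $1/2$. For large $L$, one of the two sums over primes in \eqref{amp1} and \eqref{amp3} is therefore $\gtrsim L/\log L$, and \eqref{amp2} follows. For bounded $L$, it follows from \eqref{amp0}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:L2}}\label{SS:L2}
By duality, it suffices to bound $|\int\overline\psi\,d\mu|^2$ for $\mu=\gamma_*(\chi_If\,ds)$, where $\|f\|_{L^2}\leq1$ and $\widehat f$ is supported in $E_\theta$. We split $\mu$ into pieces with $\ell=\ell(\theta)$, using a partition of unity. The bound $\theta^{-1}$ is \eqref{amp0}.

For the other bound we take $L=\theta^{-1/2}$. Let $1\leq Y\leq4L^2$, so that $Y\theta\leq4$. Divide $3I$ into $O(1+Y\kappa\Lambda)$ intervals of length at most $\ell_1=\min(\Lambda,(Y\kappa)^{-1})$. The Frenet equations say that $u(s)^{-1}u'(s)$ differs from the generator of $A$ by $O(\kappa)$. On an interval with endpoint $s_*$, we thus have
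\begin{align*}
u(s)=u(s_*)a(s-s_*)+O(Y^{-1}).
\end{align*}
Also, $\Omega(d)$ is within $O(\theta)=O(Y^{-1})$ of $\{a(\tau):|\tau|\leq C_0d\}$. So the part of $\Omega_J(d)$ that comes from centers $s_{J'}$ in this interval lies within $O(Y^{-1})$ of the curve
\begin{align*}
\{u_J\,a(\tau)\,u(s_*)^{-1}:|\tau|\lesssim d+\ell_1\}.
\end{align*}
Summing over the intervals, and using $(1+Y\kappa\Lambda)\ell_1\leq2\Lambda$, we obtain
\begin{align*}
\cN(\Omega_J(d),Y^{-1})\lesssim(1+Y\kappa\Lambda)(1+Yd+Y\ell_1)\lesssim Y+Y^2\kappa d.
\end{align*}

Recall that $\kappa\ell\leq\theta$. For $d=\ell$, this gives $Y^2\kappa d\lesssim Y$. For $d>\ell$, it gives
\begin{align*}
w(d)\,\kappa d\leq\lambda^{\frac12}\theta\,\kappa\ell\,d^{\frac12}\lesssim\lambda^{\frac12}\theta^2.
\end{align*}
Hence \eqref{cover} holds with $F(Y)=1+\lambda^{1/2}\theta^2Y$. By \eqref{amp2},
\begin{align*}
\Big|\int\overline\psi\,d\mu\Big|^2\lessapprox\theta^{-1}\big(L^{-1}+\lambda^{\frac12}\theta^2\big)=\theta^{-\frac12}+\lambda^{\frac12}\theta,
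\end{align*}
as required. \qed

\begin{remark}
The term $\lambda^{1/2}\theta$ is the size that Park finds for a single deck transformation. It matches the local bound $\theta^{-1}$ at $\theta=\lambda^{-1/4}$, and this is where the exponent $1/8$ comes from.
\end{remark}

\subsection{Proof of Proposition \ref{prop:sup}}
Fix $s_0$, and write
\begin{align*}
\overline{v_\theta(s_0)}=(\lambda\theta^2)^{\frac12}\int\overline{v(s)}f(s)\,ds,\qquad f(s)=\frac{(\lambda\theta^2)^{-\frac12}}{2\pi}\int e^{i\nu(s-s_0)}\beta_\theta(\nu)\,d\nu.
\end{align*}
Then $\|f\|_{L^2}\lesssim1$, the Fourier transform of $f$ is supported in $E_\theta$, and $f$ decays rapidly in $\lambda\theta^2|s-s_0|$. Take $\ell=\lambda^\epsilon/(\lambda\theta^2)$, which satisfies \eqref{ell} because $\theta\geq\theta_0$. Up to a negligible error, the integral is then a bounded multiple of $\int\overline\psi\,d\mu_J$ for a single piece $\mu_J$.

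In this case $\Omega_J(d)$ is a conjugate of $\Omega(d)$, and so
\begin{align*}
\cN(\Omega_J(d),Y^{-1})\lesssim(1+Y\theta)(1+Yd)(1+Y\min(d,\theta))\lesssim Y+Yd\,(1+Y\theta)^2.
\end{align*}
By \eqref{weight} and the choice of $\ell$, we have $w(d)d\lessapprox\ell^{1/2}$. Since $\ell\leq1$ and $\ell^{1/2}\theta^2\lessapprox\lambda^{-1/2}\theta$, the bound \eqref{cover} holds with
\begin{align*}
F(Y)=1+\lambda^{-\frac12}\theta Y^2.
\end{align*}
We apply \eqref{amp2} with $L=\lambda^{1/6}\theta^{-1/3}$ and obtain
\begin{align*}
|v_\theta(s_0)|^2\lessapprox\lambda\theta^2\cdot\theta^{-1}\big(L^{-1}+\lambda^{-\frac12}\theta L^2\big)\lesssim\lambda^{\frac56}\theta^{\frac43}.
\end{align*}
This proves the proposition. \qed

\subsection{Proof of Proposition \ref{prop:geo}}
Let $\mu$ be as in \S\ref{SS:L2}. On a geodesic we have $u(s)=u(0)a(s)$. So every set $\Omega_J(d)$ lies within $O(\theta)$ of a bounded arc of the subgroup $u(0)Au(0)^{-1}$. For every $Y\geq1$, it follows that
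\begin{align*}
\cN(\Omega_J(d),Y^{-1})\lesssim Y(1+Y\theta)^2.
\end{align*}
Since $w\leq1$, the bound \eqref{cover} holds with $F(Y)=(1+Y\theta)^2$. Taking $L=\theta^{-2/3}$ in \eqref{amp2} gives
\begin{align*}
\|v_\theta\|_{L^2}^2\lessapprox\theta^{-1}\big(L^{-1}+L^2\theta^2\big)\lesssim\theta^{-\frac13}.
\end{align*}

Now assume \eqref{hyp}. If $\theta^{-1}<\lambda^\eta$, then \eqref{amp0} already gives the claim. Otherwise $L=\theta^{-1}$ lies in $[\lambda^\eta,\lambda^{1/2}]$ by \eqref{theta0}, and $F(2L)\lesssim1$. By \eqref{amp1} and \eqref{hyp},
\begin{align*}
\|v_\theta\|_{L^2}^2\lessapprox\theta^{-1}L\cdot\lambda^{2\eta}L^{-2}=\lambda^{2\eta}.
\end{align*}
This proves Proposition \ref{prop:geo}. By the reductions in \S\ref{S:reduction}, Theorems \ref{thm:curves} and \ref{thm:geodesics} follow. \qed

\section{Proof of Corollary \ref{cor}}\label{S:cor}

Extend $\gamma$ slightly past its endpoints, and let $\gamma_y$ be the parallel curve at signed distance $y$. For small $\delta$, the curves $\gamma_y$ with $|y|\leq\delta$ cover $N_\delta(\gamma)$ with bounded Jacobian. Their lengths, their geodesic curvatures, and the derivatives of those curvatures are bounded uniformly in $y$. Theorem \ref{thm:curves} then gives
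\begin{align*}
\int_{N_\delta(\gamma)}|\psi|^2\lesssim\int_{-\delta}^\delta\|\psi\|_{L^2(\gamma_y)}^2\,dy\lesssim\delta\lambda^{\frac14+\epsilon}.
\end{align*}

If $\gamma$ is a geodesic, let $\gamma^\perp$ be the unit-speed geodesic that meets it orthogonally at its midpoint $\gamma^\perp(0)$. This time let $\gamma_y$ be the geodesic segment of length $2$ that is centered at $\gamma^\perp(y)$ and orthogonal to $\gamma^\perp$. The segments with $|y|\leq C\delta$ cover $N_\delta(\gamma)$ with bounded Jacobian. The same computation, with Theorem \ref{thm:geodesics} in place of Theorem \ref{thm:curves}, gives the bound $C\delta\lambda^{1/6+\epsilon}$. \qed

\end{document}
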